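\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{hyperref}
\usepackage[margin=2cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\E}{\mathbb{E}}

\title{The size of the gap in the fundamental inequality\\ for cocompact Fuchsian and reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the largest possible dimension of the hitting measure of a random walk of range $R$ on a closed hyperbolic surface group lies between $1-e^{-cR}$ and $1-e^{-CR}$. We also give a quantitative dimension drop for every cocompact Fuchsian or reflection group.
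\end{abstract}

\section{Introduction}

Let $\Gamma$ be a discrete cocompact group of isometries of $\HH$. It may be a Fuchsian group, or the Coxeter group $\Gamma_{n,m}$ generated by the reflections in the sides of a regular $n$-gon with angles $2\pi/m$. We call $\Gamma$ a \textbf{surface group} if it is torsion-free and preserves orientation. Fix $o\in\HH$ and put $|\gamma|=\dist(o,\gamma o)$.

A probability measure $\mu$ on $\Gamma$ has \textbf{range at most $R$} if $|s|\le R$ on its support. It is \textbf{non-elementary} if its support generates a non-elementary subgroup. The random walk $(X_n)$ driven by $\mu$ has \textbf{Avez entropy} and \textbf{drift}
\[
h=\lim_{n\to\infty}\frac{-\E\log\mu^{*n}(X_n)}{n},\qquad l=\lim_{n\to\infty}\frac{\E|X_n|}{n}.
\]
The logarithmic volume of $\Gamma$ is $1$, so the \textbf{fundamental inequality} of Guivarc'h \cite{Gui80} reads $h\le l$.

The singularity conjecture \cite{KLP11} predicted strict inequality for finitely supported $\mu$. Kosenko \cite{Kos21} and Carrasco, Lessa and Paquette \cite{CLP21} proved it for walks attached to regular polygons, and further families were treated in \cite{KT22,BKT25}. In 2026 the conjecture was proved for cocompact Fuchsian groups by B\'enard \cite{Ben26} and, independently, by Kosenko and Tiozzo \cite{KT26}. Bogachev \cite{Bog26} extended it to many lattices of $\mathbb{H}^n$, including all cocompact reflection groups. These three proofs assume absolute continuity, derive an exact identity, and contradict it. They give no estimate of $l-h$. On the other hand, Furstenberg's infinitely supported walks \cite{Fur71} have $h=l$. This leaves the following problem.

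\medskip
\textbf{Question 1:} how close to $1$ can $h/l$ be for a walk of range $R$?
\medskip

For surface groups we determine the order of the answer.

\begin{theorem}\label{sharp}
Let $\Gamma$ be a surface group. There are constants $C,c>0$, depending only on $\Gamma$ and $o$, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For every $R\ge2$ and every non-elementary $\mu$ of range at most $R$,
\[
h\le(1-e^{-CR})\,l .
\]
\item For every large $R$ there is a measure $\mu$ of range at most $R$, whose support generates $\Gamma$ as a semigroup, such that $h\ge(1-e^{-cR})\,l$.
\end{enumerate}
\end{theorem}

Part (1) needs no symmetry, and it is uniform in the weights, however small they are. In the presence of torsion or reflections we obtain a weaker bound.

\begin{theorem}\label{general}
Let $\Gamma$ be any discrete cocompact group of isometries of $\HH$. There is a constant $C$, depending only on $\Gamma$ and $o$, with the following property. Let $R\ge2$, and let $\mu$ have range at most $R$. Suppose that its support generates $\Gamma$ and that $\mu(s)\ge e^{-R}$ on the support. Then
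\[
h\le\bigl(1-e^{-CR^2\log R}\bigr)\,l .
\]
\end{theorem}

\noindent
\textbf{Remark.} Every finitely supported generating measure satisfies these hypotheses for some $R$. Part (2) of Theorem \ref{sharp} holds for every cocompact $\Gamma$. We do not know the true order of the gap for groups such as $\Gamma_{n,m}$, we do not determine the optimal constants $c$ and $C$, and we prove nothing in higher dimension or higher rank.

\medskip
For non-elementary $\mu$, the points $X_no$ converge almost surely to a point $\xi\in S^1$. The law $\nu$ of $\xi$ is the \textbf{hitting measure}. It is $\mu$-stationary and has no atoms.

\medskip
\textbf{Question 2:} how large can the dimension of $\nu$ be for a walk of range $R$?
\medskip

The two questions are equivalent, by the following result.

\begin{theorem}[{\cite{Led83,Tan19}}]\label{dimension}
Let $\mu$ be non-elementary, with $\sum\mu(s)|s|<\infty$. Then $l>0$, and for $\nu$-almost every $\xi$,
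\[
\lim_{r\to0}\frac{\log\nu(B(\xi,r))}{\log r}=\frac hl .
\]
\end{theorem}

Thus, on a surface group, the supremum of $\dim\nu$ over walks of range at most $R$ lies between $1-e^{-cR}$ and $1-e^{-CR}$ for large $R$.

\subsection{Our approach}

Put $\eps=1-h/l$, and suppose first that $\Gamma$ is a surface group. Let $\omega$ be a holomorphic $1$-form on $\Gamma\backslash\HH$ and let $\chi(s)=\exp\int_o^{so}\omega$. The function $\exp\int_o^z\omega$ is harmonic. We show that a walk with small $\eps$ almost inherits the corresponding mean value property:
\begin{equation}\label{idea}
\Bigl|1-\sum_s\mu(s)\chi(s)\Bigr|\cdot\Bigl|1-\sum_s\mu(s)\chi(s)^{-1}\Bigr|\le e^{CR}\eps^{c}.
\end{equation}
If the imaginary parts of the periods of $\omega$ lie in $2\pi\mathbb Z$, then $\chi$ is real and positive. Strict convexity of the exponential then keeps the left side away from zero for $\omega$ or for $2\omega$.

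To prove \eqref{idea}, we compare the variance of twisted winding along the walk with its variance along Lebesgue-typical geodesics. This comparison, and the rational dependence of the first variance on the twisting character, are the ideas of B\'enard \cite{Ben26}, who builds on Guivarc'h and Le Jan \cite{GLJ93}. B\'enard also observes that uniqueness of harmonic representatives fails at the characters $\chi$ above. We add two steps. First, we make the comparison stable, with an error that is a power of $\eps$ and is uniform in $\mu$. The use of Pinsker's inequality for such purposes is standard; see, for example, \cite{Kad15}. Second, we continue the comparison analytically to a pole of the geometric variance. This replaces the Chern class obstruction of \cite{Ben26} by an inequality.

Part (2) of Theorem \ref{sharp} is obtained by truncating a discretization of the kind introduced in \cite{Fur71,LS84}.

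\section{Definitions}

\subsection{Groups and random walks}

We use the disc model of curvature $-1$, with $o=0$. Fix a surface subgroup $\Gamma_0\subset\Gamma$ of finite index $J$, taking $\Gamma_0=\Gamma$ if $\Gamma$ is a surface group. Fix representatives $x_1,\dots,x_J$ of $\Gamma_0\backslash\Gamma$. The surface $S=\Gamma_0\backslash\HH$ has genus $g\ge2$.

Throughout, $R\ge2$. The letters $C,c$ denote positive constants that may change from line to line. They never depend on $\mu$ or $R$. In particular, $e^{CR}$ absorbs constants and powers of $R$.

We write $X_n=s_1\cdots s_n$ with independent steps of law $\mu$. The \textbf{Markov operator} is $P\varphi(x)=\sum_s\mu(s)\varphi(xs)$. Adding or removing an atom at $e$ does not change $\nu$, so it does not change $\eps=1-h/l$.

\begin{lemma}\label{lazy}
Suppose that $\sum_s\mu(s)\|\varphi-\varphi(\cdot\,s)\|^2\ge8\kappa\|\varphi\|^2$ for all $\varphi\in\ell^2(\Gamma)$. Then the Markov operator of $(\delta_e+\mu)/2$ has norm at most $1-\kappa$.
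\end{lemma}

\begin{proof}
By convexity and the parallelogram law,
\[
\|(\varphi+P\varphi)/2\|^2\le\|\varphi\|^2-\tfrac14\sum_s\mu(s)\|\varphi-\varphi(\cdot\,s)\|^2\le(1-2\kappa)\|\varphi\|^2.\qedhere
\]
\end{proof}

We will verify the hypothesis using Kesten's theorem \cite{Kes59}: if $a,b$ freely generate a free subgroup, then
\begin{equation}\label{kesten}
\|\varphi-\varphi(\cdot\,a)\|^2+\|\varphi-\varphi(\cdot\,b)\|^2\ge(4-2\sqrt3)\|\varphi\|^2 .
\end{equation}

\subsection{Characters}

Let $\mathcal H\cong H^1(S,\mathbb C)$ be the space of complex harmonic $1$-forms on $S$, and let $\Omega\subset\mathcal H$ be the subspace of holomorphic forms. We write $\alpha\cdot\beta$ for the complex \emph{bilinear} extension of the metric on $1$-forms, and $\langle\alpha,\beta\rangle$ for its mean over $S$. For functions, $\langle\varphi,\varphi'\rangle$ is the mean of $\varphi\varphi'$. Note that $\omega\cdot\omega=0$ for $\omega\in\Omega$.

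For $\theta\in\mathcal H$ put $u_\theta(z)=\int_o^z\theta$ and $\chi_\theta(\gamma)=e^{u_\theta(\gamma o)}$. Then $\chi_\theta$ is a character of $\Gamma_0$. It is unitary when $\theta$ is imaginary.

\begin{definition}
Let $V_\theta$ be the space of functions $v:\Gamma\to\mathbb C$ with $v(\gamma x)=\chi_\theta(\gamma)v(x)$ for $\gamma\in\Gamma_0$. Evaluation at $x_1,\dots,x_J$ identifies it with $\mathbb C^J$. Let $P_\theta$ be the matrix of $P$ on $V_\theta$, and put
\[
p(\theta)=\det(I-P_\theta),\qquad D(\theta)=p(\theta)\,p(-\theta).
\]
\end{definition}

The $(i,j)$ entry of $P_\theta$ is $\sum\mu(s)\chi_\theta(x_isx_j^{-1})$, summed over $s$ with $x_is\in\Gamma_0x_j$. Hence, if $\mu$ has range at most $R$,
\begin{equation}\label{expsum}
D(\theta)=\sum_{n\in H_1(S,\mathbb Z),\ \|n\|\le CR}a_ne^{\theta(n)},\qquad\sum_n|a_n|\le C .
\end{equation}
For $J=1$ we have $p(\theta)=1-\sum\mu(s)\chi_\theta(s)$.

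We will use the following standard consequence of the two-constants theorem. It is obtained by applying that theorem in one variable at a time, and then along a chain of polydiscs.

\begin{lemma}\label{smallness}
Let $U\subset\mathbb C^n$ be open and connected, let $K\subset U$ be compact, and let $U'$ be a nonempty open subset of $U$ or of $U\cap\mathbb R^n$. There is $c>0$ with the following property. If $\Phi$ is holomorphic, $|\Phi|\le M$ on $U$, and $|\Phi|\le\delta M$ on $U'$ with $\delta\le1$, then $|\Phi|\le\delta^cM$ on $K$.
\end{lemma}

\section{The main results}

In Sections \ref{sec:variance} and \ref{sec:pole} we work under the following hypothesis. Here $C_0$ is a fixed constant, on which $C$ and $c$ may depend.

\begin{itemize}
\item[(H)] The measure $\mu$ is non-elementary and has range at most $R$. The group generated by its support is transitive on $\Gamma_0\backslash\Gamma$. The norm of $P$ on $\ell^2(\Gamma)$ is at most $1-\kappa$, where $\kappa=e^{-C_0R}$.
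\end{itemize}
It implies
\begin{equation}\label{decay}
\mu^{*n}(\gamma)\le(1-\kappa)^n,\qquad l\ge h\ge\kappa .
\end{equation}

\subsection{The variance of winding}\label{sec:variance}

Let $r_\xi$ be the geodesic ray from $o$ to $\xi=\lim X_no$, and let $\tau(u)=\min\{n:|X_n|\ge u\}$.

\begin{lemma}\label{tracking}
For all $u\ge0$ we have $\E\dist(X_{\tau(u)}o,r_\xi(u))^2\le e^{CR}$. Moreover, $\tau(u)/u\to1/l$ almost surely and in $L^1$.
\end{lemma}

\begin{proof}
Let $I$ be an arc of length $e^{-t}$, with $t$ large. A trajectory converging to a point of $I$ must cross the geodesic joining the ends of the doubled arc. This geodesic is at distance at least $t-C$ from $o$. So the trajectory comes within $R$ of it at some time $n\ge(t-C)/R-1$. At most $C(n+1)Re^R$ elements $\gamma$ with $|\gamma|\le nR$ have $\gamma o$ within $R$ of a given geodesic. Summing \eqref{decay} gives
\[
\nu(I)\le\exp\bigl(CR-\kappa t/(2R)\bigr).
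\]

Put $x=X_{\tau(u)}o$, and let $Z$ be the Gromov product of $o$ and $\xi$ based at $x$. The condition $Z>t$ confines $\xi$ to an arc of visual length at most $Ce^{-t}$ as seen from $x$. By the strong Markov property, $X_{\tau(u)}^{-1}\xi$ has law $\nu$ and is independent of $X_{\tau(u)}$. Hence $\mathbb P(Z>t)\le\exp(CR-\kappa t/(2R))$, and $\E Z^2\le e^{CR}$. The point $x$ is within $Z+C$ of $r_\xi$, and $u\le\dist(o,x)\le u+R$. Therefore $\dist(x,r_\xi(u))\le2Z+R+C$, which proves the first claim.

Almost sure convergence follows from $|X_n|/n\to l$. Uniform integrability follows from $\mathbb P(\tau(u)>n)\le\mathbb P(|X_n|<u)\le Ce^u(1-\kappa)^n$.
\end{proof}

Let $\theta\in\mathcal H$ be imaginary. Let $\alpha$ be a harmonic $1$-form on $\HH$ with $\gamma^*\alpha=\chi_\theta(\gamma)\alpha$ for $\gamma\in\Gamma_0$ and with $\sup|\alpha|\le1$. Let $F$ be a primitive of $\alpha$. It is harmonic and $1$-Lipschitz. The function $|\alpha|^2$ descends to $S$, and we put
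\[
\sigma^2=\frac{2}{\operatorname{Area}(S)}\int_S|\alpha|^2 .
\]

Let $T$ be a positive integer multiple of $\log2$, and put $y_k=e^{-kT}$. Cut $S^1$ into nested arcs, those of level $k$ having length $2\pi y_k$. For an arc $I$ of level $k$ with midpoint $e^{ix}$, put $z_I=e^{ix-y_k}$. Let $I_k(\xi)$ be the arc of level $k$ containing $\xi$, and put $z_k(\xi)=z_{I_k(\xi)}$. This point is within distance $C$ of $r_\xi(kT)$. Define
\[
Y_k(\xi)=|F(z_{k+1}(\xi))-F(z_k(\xi))|\le CT,\qquad \mathcal V_K=\frac1K\sum_{k<K}\int Y_k^2\,d\nu .
\]

\begin{lemma}\label{blocks}
We have $\limsup_{K\to\infty}|\mathcal V_K-\sigma^2T|\le C(T^{1/2}+T^{5/2}\eps^{1/2})$.
\end{lemma}

\begin{proof}
We first compute with Lebesgue measure. Solve $\Delta\psi=|\alpha|^2-\sigma^2/2$ on $S$, with $\psi$ of mean zero. Elliptic estimates give $|\psi|+|d\psi|\le C$. Fix an arc $I$ of level $k$. Since $\Delta\log(1-|z|^2)=-1$, the function
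\[
W(z)=|F(z)-F(z_I)|^2-2\psi(z)+\sigma^2\log(1-|z|^2)
\]
is harmonic. Write $z=e^{ix-y}$, with $e^{ix}\in I$ and $0<y\le y_k$. In these coordinates the hyperbolic metric is comparable to $y^{-2}(dx^2+dy^2)$, so
\[
|W_x|+|W_y|\le C\,\frac{1+\log(y_k/y)}{y}.
\]
Let $A(y)$ be the mean of $W$ over $x$. Then $|A'(y_k)|\le C/y_k$. Since $W_{yy}=-W_{xx}$, we also have $|A''(y)|\le C(1+\log(y_k/y))/(yy_k)$. Integrating twice gives $|A(y)-A(y_k)|\le C$ for all $y\le y_k$.

Taking $y=y_{k+1}$, we see that $|F(e^{ix-y_{k+1}})-F(z_I)|^2$ has mean $\sigma^2T+O(1)$ over $I$. Replacing $e^{ix-y_{k+1}}$ by $z_{k+1}(e^{ix})$ changes $F$ by $O(1)$. So the Lebesgue mean of $Y_k^2$ over $I$ is $\sigma^2T+O(T^{1/2})$.

For $\nu(I)>0$, put
\[
\mathrm{KL}_I=\sum_{I'}\frac{\nu(I')}{\nu(I)}\log\frac{e^T\nu(I')}{\nu(I)},
\]
where $I'$ runs over the arcs of level $k+1$ in $I$. The function $Y_k$ is constant on each $I'$. By Pinsker's inequality, its mean squares over $I$ for $\nu$ and for Lebesgue measure differ by at most $CT^2\,\mathrm{KL}_I^{1/2}$. Finally, by telescoping, Theorem \ref{dimension} and Fatou's lemma,
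\[
\frac1K\sum_{k<K}\ \sum_{I\text{ of level }k}\nu(I)\,\mathrm{KL}_I=T+\frac1K\int\log\nu(I_K(\xi))\,d\nu(\xi)\le\eps T+o(1).
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We now compute the same quantity along the walk. Put $f(x)=F(xo)$ for $x\in\Gamma$. For $\gamma\in\Gamma_0$, the function $f(\gamma x)-\chi_\theta(\gamma)f(x)$ does not depend on $x$. Hence $Pf-f\in V_\theta$. If $p(\theta)\ne0$, there is a unique $v\in V_\theta$ with $v-Pv=Pf-f$. Then $f+v$ is $P$-harmonic. Put
\[
Q(x)=\sum_s\mu(s)\,|(f+v)(xs)-(f+v)(x)|^2,\qquad \overline Q=\frac1J\sum_{i=1}^JQ(x_i).
\]
Both $Q(x)$ and $|v(x)|$ depend only on the coset $\Gamma_0x$.

\begin{proposition}\label{variance}
If $p(\theta)\neq0$, then
\[
\bigl|\overline Q/l-\sigma^2\bigr|\le e^{CR}(1+\|v\|_\infty)^2\,\eps^{1/16}.
\]
\end{proposition}

\begin{proof}
The process $M_n=(f+v)(X_n)$ is a martingale with bounded increments. Put $\tau_k=\tau(kT)$. Optional stopping gives
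\[
\frac1K\sum_{k<K}\E|M_{\tau_{k+1}}-M_{\tau_k}|^2=\frac1K\,\E\sum_{n<\tau_K}Q(X_n).
\]
The chain $\Gamma_0X_n$ is irreducible, and its stationary distribution is uniform. By its ergodic theorem and Lemma \ref{tracking}, the right side tends to $\overline QT/l$.

Lemma \ref{tracking} also gives $\|F(z_k(\xi))-M_{\tau_k}\|_{L^2}\le e^{CR}+\|v\|_\infty$. By Minkowski's inequality,
\[
\limsup_{K\to\infty}\bigl|\mathcal V_K^{1/2}-(\overline QT/l)^{1/2}\bigr|\le2(e^{CR}+\|v\|_\infty).
\]
Combining this with Lemma \ref{blocks} and dividing by $T^{1/2}$, we obtain
\[
\bigl|(\overline Q/l)^{1/2}-\sigma\bigr|\le2(e^{CR}+\|v\|_\infty)T^{-1/2}+CT^{-1/4}+CT^{3/4}\eps^{1/4}.
\]
Choose $T\in[\eps^{-1/4},2\eps^{-1/4}]$, or let $T\to\infty$ if $\eps=0$. Since $\sigma^2\le2$, the claim follows.
\end{proof}

\subsection{Holomorphic characters}\label{sec:pole}

This section proves the general form of \eqref{idea}.

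\begin{proposition}\label{holomorphic}
For every bounded subset of $\Omega$ there are $C,c>0$ such that, for all $\omega$ in that subset,
\[
|D(\omega)|\le e^{CR}\eps^c .
\]
\end{proposition}

We begin with the geometric side, which does not involve $\mu$. Multiplication by $e^{u_\theta}$ identifies functions and forms on $S$ with $\chi_\theta$-equivariant ones on $\HH$. It turns $d$, $d^*$ and $-\Delta$ into
\[
d_\theta=d+\theta\wedge{},\qquad\delta_\theta\beta=d^*\beta-\theta\cdot\beta,\qquad L_\theta\varphi=\delta_\theta d_\theta\varphi=d^*d\varphi-2\,\theta\cdot d\varphi-(\theta\cdot\theta)\varphi .
\]
We have $\langle d_{-\theta}\varphi,\beta\rangle=\langle\varphi,\delta_\theta\beta\rangle$, so the transpose of $L_\theta$ is $L_{-\theta}$.

By analytic perturbation theory \cite[Chapter VII]{Kat66}, there is a ball $U$ about $0$ in $\mathcal H$ on which $L_\theta$ has exactly one eigenvalue $\lambda(\theta)$ near $0$. This eigenvalue is simple and holomorphic in $\theta$, as is its eigenfunction $\varphi_\theta$ of mean $1$. Where $\lambda(\theta)\ne0$,
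\begin{equation}\label{resolvent}
L_\theta^{-1}=\frac{1}{\lambda(\theta)}\,\frac{\langle\,\cdot\,,\varphi_{-\theta}\rangle}{\langle\varphi_\theta,\varphi_{-\theta}\rangle}\,\varphi_\theta+(\text{an operator holomorphic on }U).
\end{equation}
Since $L_{\pm\theta}1=-\theta\cdot\theta$, we have
\begin{equation}\label{expansion}
\lambda(\theta)=-\langle\theta,\theta\rangle+O(|\theta|^3),\qquad\varphi_\theta=1+O(|\theta|^2)\ \text{ in }C^1,\qquad\lambda=0\ \text{ on }U\cap\Omega .
\end{equation}

Choose an annulus separating $S$ into two subsurfaces $S_0,S_1$ of positive genus. Choose a smooth real function $\rho$ equal to $j$ on $S_j$, with $d\rho$ supported inside the annulus. The core curve is null-homologous. So on the annulus $\theta=dw_\theta$, where $w_\theta$ is normalized to vanish at a fixed point. Put
\[
\alpha_\theta=\rho\theta+(1-e^{-w_\theta})\,d\rho=d_\theta\rho-e^{-w_\theta}d\rho .
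\]
Then $d_\theta\alpha_\theta=0$. Define
\[
E(\theta)=\langle\alpha_\theta,\alpha_{-\theta}\rangle-\langle L_\theta^{-1}\delta_\theta\alpha_\theta,\ \delta_{-\theta}\alpha_{-\theta}\rangle,\qquad N(\theta)=\lambda(\theta)E(\theta).
\]
By \eqref{resolvent}, $N$ is holomorphic on $U$. Shrinking $U$, we may assume that $\lambda$ and $N$ are bounded.

\begin{lemma}\label{pole}
There is a quadratic form $q$ on $\mathcal H$, not a multiple of $\langle\theta,\theta\rangle$, such that $N(\theta)=-q(\theta)^2+O(|\theta|^5)$ on the set $\{\lambda=0\}$.
\end{lemma}

\begin{proof}
We have $\alpha_\theta=\beta_\theta+O(|\theta|^2)$, where $\beta_\theta=\rho\theta+w_\theta\,d\rho$ is closed and linear in $\theta$. Put $q(\theta)=\langle\beta_\theta,\theta\rangle$. By \eqref{expansion},
\[
\langle\delta_\theta\alpha_\theta,\varphi_{-\theta}\rangle=\langle\alpha_\theta,d_{-\theta}\varphi_{-\theta}\rangle=-q(\theta)+O(|\theta|^3).
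\]
The same holds with $\theta$ replaced by $-\theta$. Substituting in \eqref{resolvent} gives the formula for $N$.

The form $\beta_\theta$ has the same periods as $\theta$ on $S_1$, and zero periods on $S_0$. So $q(\theta)=\langle\theta,\theta\rangle$ if $\theta$ has zero periods on $S_0$, and $q(\theta)=0$ if $\theta$ has zero periods on $S_1$. There are nonzero real forms of both kinds, so $q$ is not a multiple of $\langle\theta,\theta\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holomorphic}]
We may assume that $p\not\equiv0$.

\smallskip
\emph{Step 1: clearing denominators.} For $\theta\in\mathcal H$ define functions on $\Gamma$ by
\[
f_\theta(x)=\int_o^{xo}e^{u_\theta}\alpha_\theta,\qquad G_\theta=p(\theta)f_\theta+\operatorname{adj}(I-P_\theta)(Pf_\theta-f_\theta).
\]
Here $\operatorname{adj}$ is the adjugate matrix, acting on $Pf_\theta-f_\theta\in V_\theta$. The increments of $G_\theta$ do not change if we add to $f_\theta$ a constant or an element of $V_\theta$. Put
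\[
\Psi(\theta)=\frac1J\sum_{i,s}\mu(s)\bigl(G_\theta(x_is)-G_\theta(x_i)\bigr)\bigl(G_{-\theta}(x_is)-G_{-\theta}(x_i)\bigr),
\]
\[
\Phi=\lambda\Psi/l-2DN .
\]
The function $\Phi$ is holomorphic on $U$. By the bound on the range and \eqref{decay}, it satisfies $|\Phi|\le e^{CR}$ there.

\smallskip
\emph{Step 2: $\Phi$ is small.} Let $\theta\in U$ be imaginary and nonzero, with $p(\theta)\ne0$. Then $L_\theta$ is invertible and $\overline{\alpha_\theta}=\alpha_{-\theta}$. The form
\[
\alpha=e^{u_\theta}\bigl(\alpha_\theta-d_\theta L_\theta^{-1}\delta_\theta\alpha_\theta\bigr)
\]
is harmonic and $\chi_\theta$-equivariant. The mean of $|\alpha|^2$ is $E(\theta)$, which is at most $\langle\alpha_\theta,\alpha_{-\theta}\rangle\le C$. By the interior estimate for harmonic forms, $\sup|\alpha|\le C$. So Proposition \ref{variance} applies after rescaling by a constant, with $\sigma^2=2E(\theta)$.

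The function $f$ attached to $\alpha$ differs from $f_\theta$ by a constant and an element of $V_\theta$. Hence $G_\theta$ has the same increments as $p(\theta)(f+v)$, and
\[
\Psi(\theta)=|p(\theta)|^2\,\overline Q,\qquad D(\theta)=|p(\theta)|^2 .
\]
Since $\|Pf-f\|_\infty\le CR$, Cramer's rule gives $|p(\theta)|\,\|v\|_\infty\le CR$. Multiplying the estimate of Proposition \ref{variance} by $|\lambda(\theta)|\,|p(\theta)|^2$, we get
\[
|\Phi(\theta)|\le e^{CR}\eps^{1/16}.
\]
By continuity this holds for all imaginary $\theta\in U$. By Lemma \ref{smallness}, $|\Phi|\le e^{CR}\eps^c$ on $\frac12U$. In particular,
\begin{equation}\label{onpole}
|D(\theta)N(\theta)|\le e^{CR}\eps^c\qquad\text{if }\theta\in\tfrac12U\text{ and }\lambda(\theta)=0 .
\end{equation}

\smallskip
\emph{Step 3: removing $N$.} Fix $\omega_0\in\Omega\setminus\{0\}$. The function $\lambda(t\theta)/t^2$ is holomorphic near $(t,\theta)=(0,\omega_0)$, and equals $-\langle\theta,\theta\rangle$ at $t=0$. Its derivative in $\theta$ at $(0,\omega_0)$ is nonzero, because $\langle\omega_0,\overline{\omega_0}\rangle>0$. So near this point its zero set is a manifold $\Sigma$, biholomorphic to a polydisc having $t$ as one coordinate. We take $\Sigma$ so small that $t\theta\in\frac12U$ on it. By \eqref{expansion}, $\Sigma$ contains all $(t,\omega)$ near $(0,\omega_0)$ with $\omega\in\Omega$.

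The cone $\langle\theta,\theta\rangle=0$ is irreducible, since $\dim\mathcal H\ge4$. The form $q$ is not a multiple of its equation, so $q$ does not vanish on any open piece of the cone. By Lemma \ref{pole}, $N(t\theta)$ is therefore not identically zero on $\Sigma$. So $|N(t\theta)|\ge c$ on a nonempty open subset of $\Sigma$, which does not depend on $\mu$. On this subset, \eqref{onpole} gives $|D(t\theta)|\le e^{CR}\eps^c$.

By \eqref{expsum}, $|D|\le e^{CR}$ on any fixed bounded set. Lemma \ref{smallness}, applied on $\Sigma$, extends the bound $e^{CR}\eps^c$ to a neighbourhood of $(0,\omega_0)$ in $\Sigma$. So the bound holds for $D$ on a fixed nonempty open subset of $\Omega$. A last application of Lemma \ref{smallness}, on a ball in $\Omega$, finishes the proof.
\end{proof}

\subsection{Surface groups}

In Sections \ref{sec:degenerate} and \ref{sec:nondegenerate}, $\Gamma=\Gamma_0$ is a surface group. To prove part (1) of Theorem \ref{sharp} we may assume that $\mu(e)=0$. There are two cases, according to whether $\mu$ is almost carried by a cyclic subgroup.

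\subsubsection{Degenerate case}\label{sec:degenerate}

\begin{proposition}\label{degenerate}
There is $c_0>0$ with the following property. Let $\mu$ be non-elementary, of range at most $R$, with $\mu(e)=0$. If $\mu(H)\ge1-c_0R^{-2}$ for a cyclic subgroup $H$, then $h\le l/2$.
\end{proposition}

\begin{proof}
We may assume that $H=\langle t\rangle$ is maximal cyclic. Put $\eta=1-\mu(H)$, so that $0<\eta\le1/16$ if $c_0$ is small. A nontrivial power of $t$ moves $o$ by at most $R$. Hence the translation length $L$ of $t$ satisfies $c\le L\le R$, and its axis passes within $CR$ of $o$. Pass to a half-plane model in which $tz=e^Lz$ and $\dist(i,o)\le CR$. The matrices of the elements of the support then have entries at most $e^{CR}$ in absolute value.

Stop the walk just after its first step outside $H$. Its position is $t^Ks$, where $K\in\mathbb Z$ and $s\notin H$ are independent. The law $\mu'$ of $t^Ks$ is non-elementary, has finite first moment, and has hitting measure $\nu$. By Theorem \ref{dimension}, $h/l=h'/l'$, where $h',l'$ are the entropy and drift of $\mu'$. Since $h'$ is at most the Shannon entropy of $\mu'$,
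\begin{equation}\label{hprime}
h'\le\log(1+\E|K|)+CR .
\end{equation}

Put $\pi_j=\mu(t^j)/\mu(H)$, so that $\pi_0=0$. The characteristic function of $K$ is $\eta/(1-(1-\eta)\sum\pi_je^{ijx})$. Fourier inversion and Jensen's inequality give
\begin{equation}\label{spread}
\sup_k\mathbb P(K=k)\le\sum_j\pi_j\int_0^{2\pi}\frac{\eta}{\eta+(1-\cos jx)/2}\,\frac{dx}{2\pi}\le\sqrt\eta .
\end{equation}
In particular, $\E|K|\ge1/(16\sqrt\eta)$.

Let $s\notin H$ be in the support, with matrix $(s_{ij})$. It does not preserve the axis of $t$, so the commutator $[t,sts^{-1}]$ is nontrivial. Its trace is
\[
2+s_{11}s_{12}s_{21}s_{22}\,(2\sinh(L/2))^4 .
\]
Traces of nontrivial elements of $\Gamma$ stay away from $2$. So all four entries satisfy $|s_{ij}|\ge e^{-CR}$. Consequently there is $\Lambda=CR$ such that
\[
\bigl|\log|\zeta|\bigr|>\Lambda\quad\Longrightarrow\quad\bigl|\log|s\zeta|\bigr|\le\Lambda\qquad(\zeta\in\mathbb R\setminus\{0\}).
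\]

Let $\zeta$ have law $\nu$ and be independent of $(K,s)$. By stationarity, $\log|\zeta|$ has the law of $KL+\log|s\zeta|$. So \eqref{spread} gives $\mathbb P(|\log|\zeta||\le\Lambda)\le CR\sqrt\eta$, which is at most $1/4$ if $c_0$ is small. Hence $|\log|s\zeta||\le\Lambda$ with probability at least $3/4$.

Put $b(\gamma,\zeta)=2\log(\|\gamma(\zeta,1)\|/\|(\zeta,1)\|)$. Furstenberg's formula \cite{Fur63} gives
\[
l'=\E\,b(t^Ks,\zeta)\ge\E\,b(t^K,s\zeta)-CR .
\]
Direct computation shows that $b(t^k,\zeta)\ge-|k|L$ and $b(t^k,\zeta)\ge|k|L-2|\log|\zeta||-\log2$. Since $K$ is independent of $s\zeta$, we conclude that
\[
l'\ge\tfrac12L\,\E|K|-CR .
\]
Now $\E|K|\ge R/(16\sqrt{c_0})$. For small $c_0$, comparison with \eqref{hprime} gives $l'\ge2h'$.
\end{proof}

\subsubsection{Non-degenerate case}\label{sec:nondegenerate}

Suppose now that every cyclic subgroup has mass at most $1-c_0R^{-2}$. Two independent steps then fail to commute with probability at least $c_0R^{-2}$. Two non-commuting elements of a surface group freely generate a free group. By \eqref{kesten} and Lemma \ref{lazy}, the measure $(\delta_e+\mu)/2$ satisfies (H), with $C_0$ depending only on $\Gamma$ and $o$. We replace $\mu$ by this measure.

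\begin{lemma}\label{homology}
Let $m=\mu(\Gamma\setminus[\Gamma,\Gamma])$. Then $\eps\ge e^{-CR}$ or $m\ge e^{-CR}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{blocks} to a fixed harmonic form $\alpha\neq0$ on $S$, with $\theta=0$. Put $\tau_k=\tau(kT)$. Suppose that all steps between times $\tau_k$ and $\tau_{k+1}$ lie in $[\Gamma,\Gamma]$. Then $F(X_{\tau_k}o)=F(X_{\tau_{k+1}}o)$, so
\[
Y_k\le\dist(z_k(\xi),X_{\tau_k}o)+\dist(z_{k+1}(\xi),X_{\tau_{k+1}}o).
\]
Otherwise we use $Y_k\le CT$. By Wald's identity, the expected number of steps outside $[\Gamma,\Gamma]$ up to time $\tau_K$ is $m\,\E\tau_K$. Lemma \ref{tracking} now gives $\limsup\mathcal V_K\le e^{CR}+CT^3m/l$. Hence
\[
\sigma^2T\le e^{CR}+CT^{1/2}+CT^{5/2}\eps^{1/2}+CT^3m/l .
\]
Choose $T\le e^{C'R}$ so large that the first two terms on the right add up to at most $\sigma^2T/2$. Since $l\ge\kappa$, the claim follows.
\end{proof}

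\begin{proof}[Proof of Theorem \ref{sharp}(1)]
By Proposition \ref{degenerate} and Lemma \ref{homology}, we may assume (H) and $m\ge e^{-CR}$.

The maps $\omega\mapsto[\operatorname{Re}\omega]$ and $\omega\mapsto[\operatorname{Im}\omega]$ are real linear isomorphisms from $\Omega$ to $H^1(S,\mathbb R)$. Fix $\omega_1,\dots,\omega_{2g}\in\Omega$ such that the classes $[\operatorname{Im}\omega_j]/2\pi$ form a basis of $H^1(S,\mathbb Z)$. Their real parts form a basis of $H^1(S,\mathbb R)$. So for some $\omega=\omega_j$, the function $x(s)=\operatorname{Re}\int_o^{so}\omega$ satisfies $|x(s)|\ge c$ on a set of measure at least $m/(2g)$. Also $|x(s)|\le CR$ on the support. Put
\[
k(t)=\sum_s\mu(s)e^{tx(s)}-1 .
\]
Then $k(0)=0$ and $k''\ge e^{-CR}$ on $[-2,2]$.

For an integer $n$ we have $\chi_{n\omega}(s)=e^{nx(s)}$, so $D(n\omega)=k(n)k(-n)$. By Proposition \ref{holomorphic}, there are $t_1\in\{\pm1\}$ and $t_2\in\{\pm2\}$ with $|k(t_1)|+|k(t_2)|\le e^{CR}\eps^c$. Consider the second divided difference of $k$ at $0,t_1,t_2$. It is at least $\frac12\min_{[-2,2]}k''$. It is at most $|k(t_1)|+|k(t_2)|$, because the nodes are at least $1$ apart. Thus $e^{-CR}\le e^{CR}\eps^c$, which gives $\eps\ge e^{-CR}$ with a larger $C$.
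\end{proof}

\subsubsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Here $\Gamma$ may be any cocompact group. Let $\nu_z$ be the visual measure from $z\in\HH$. The mean of $\nu_w$ over $w$ in a disc centred at $z$ equals $\nu_z$.

Fix disjoint small discs of equal radius about the points of $\Gamma o$. Fix a finite symmetric generating set containing $e$. Choose $r$ so large that every disc of radius $r$ contains a small disc, and $B(o,r)$ contains the small discs of all the generators.

Start at $o$, and from the current point $z$ jump to a uniform point $w\in B(z,r)$. If $w$ lies in a small disc contained in $B(z,r)$, stop, and output a uniformly chosen $\gamma$ such that $\gamma o$ is the centre of that disc. Otherwise continue from $w$. Let $\mu_\infty$ be the law of the output. It charges every generator.

Each jump stops with probability at least $c$, so $\delta:=\mu_\infty\{|\gamma|>R\}\le Ce^{-cR}$. Given that a jump stops in a particular small disc, its endpoint is uniform in that disc. So the mean value property gives
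\[
\nu_o=\sum_\gamma\mu_\infty(\gamma)\,\nu_{\gamma o}.
\]
Iterating, we get $\mu_\infty^{*n}(\gamma)\,\nu_{\gamma o}\le\nu_o$. The density $d\nu_{\gamma o}/d\nu_o$ is continuous, with maximum $e^{|\gamma|}$. Therefore $\mu_\infty^{*n}(\gamma)\le e^{-|\gamma|}$.

Let $\mu$ be $\mu_\infty$ conditioned on $\{|\gamma|\le R\}$. Then $\mu^{*n}(\gamma)\le(1-\delta)^{-n}e^{-|\gamma|}$, which gives $h\ge l+\log(1-\delta)$. For large $R$, the measure $\mu$ dominates a fixed multiple of the uniform measure on the generators. Since $\Gamma$ is non-amenable, $\|P\|\le1-c$, and so $l\ge h\ge c$. Thus $1-h/l\le C\delta\le Ce^{-cR}$. Decreasing $c$ finishes the proof.
\end{proof}

\subsection{Reflection groups and groups with torsion}

When $J>1$, the convexity argument is not available, since $1$ need not be the Perron eigenvalue of $P_\theta$. We use instead the fact that the periods of $\Omega$ form a lattice.

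\begin{proof}[Proof of Theorem \ref{general}]
We use Koubi's theorem \cite{Kou98}: in a non-elementary hyperbolic group, for every finite generating set, two words of length bounded in terms of the group alone freely generate a free subgroup. By \eqref{kesten}, the bound $\mu(s)\ge e^{-R}$ and Lemma \ref{lazy}, the measure $(\delta_e+\mu)/2$ satisfies (H). We replace $\mu$ by this measure. By Proposition \ref{holomorphic},
\begin{equation}\label{deltaupper}
\delta:=\sup_{\omega\in\Omega,\ |\omega|\le1}|D(\omega)|\le e^{CR}\eps^c .
\end{equation}

We first show that some coefficient in \eqref{expsum} is not too small. Fix an imaginary $\theta$ such that $\chi_\theta$ has order two. Elements of $V_\theta$ are functions of mean zero on the Schreier graph $\ker\chi_\theta\backslash\Gamma$. This graph is connected and has $2J$ vertices, and its edges have weights at least $e^{-R}/2$. So for $v\in V_\theta$, in the Hermitian product of this finite graph,
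\[
\operatorname{Re}(v-Pv,v)=\tfrac12\sum_s\mu(s)\|v-v(\cdot\,s)\|^2\ge ce^{-R}\|v\|^2 .
\]
Every eigenvalue of $I-P_\theta$ therefore has modulus at least $ce^{-R}$. Thus $|D(\theta)|=|p(\theta)|^2\ge e^{-CR}$, and $\max|a_n|\ge e^{-CR}$.

Choose unitary coordinates $\Omega\cong\mathbb C^g$. The period map identifies $H_1(S,\mathbb Z)$ with a lattice in $\mathbb C^g$, in such a way that $\omega(n)=\sum_j\omega_jn_j$. Let $\|\cdot\|_B$ be the $L^2$ norm for the Gaussian probability measure with density proportional to $e^{-|\omega|^2/B}$. Then $\|e^{\omega(n)}\|_B^2=e^{B|n|^2}$. After normalization, the inner product of $e^{\omega(n)}$ and $e^{\omega(n')}$ has modulus $e^{-B|n-n'|^2/2}$. Fix $B$ so large that $\sum_{n\ne0}e^{-B|n|^2/2}\le1/2$. Diagonal dominance of the Gram matrix gives
\begin{equation}\label{focklower}
\|D\|_B^2\ge\tfrac12\sum_n|a_n|^2e^{B|n|^2}\ge e^{-CR}.
\end{equation}

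Let $D_j$ be the homogeneous part of degree $j$ of $D|_\Omega$. These parts are orthogonal. On the unit sphere, $|D_j|\le\delta$ by Cauchy's estimate, and $|D_j|\le(CR/j)^j$ for $j\ge1$ by \eqref{expsum}. The Gaussian mean of $|\omega|^{2j}$ is at most $(Cj)^j$. Hence
\[
\|D_j\|_B^2\le\min\bigl\{\delta^2(Cj)^j,\ (CR^2/j)^j\bigr\}\qquad(j\ge1).
\]
If $C_1$ is large, the terms with $j\ge C_1R^2$ contribute less than half of the right side of \eqref{focklower}. The remaining terms contribute at most $\delta^2e^{CR^2\log R}$. Therefore $\delta\ge e^{-CR^2\log R}$. Together with \eqref{deltaupper}, this proves the theorem.
\end{proof}

\end{document}
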